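\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathcal T}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Incompressible Sobolev homeomorphisms]{Approximation of incompressible Sobolev homeomorphisms in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46E35; Secondary 74B20}
\keywords{Sobolev homeomorphisms, Ball--Evans problem, incompressibility}

\begin{abstract}
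We prove that every area-preserving planar homeomorphism in $W^{1,p}$, $1<p<\infty$, is a strong limit of area-preserving diffeomorphisms, and of area-preserving piecewise affine homeomorphisms, with the same image and boundary values. This answers the incompressible Ball--Evans problem in the plane. A homeomorphism with Jacobian one almost everywhere can always be approximated in this way if $p\ge2$, but not always if $1\le p<2$. For $1<p<2$ the only obstruction is the failure of the Lusin condition $(N)$.
\end{abstract}
\maketitle

\section{Introduction}

In what follows $\Omega$ and $\Omega'$ are domains in $\R^2$. A homeomorphism $f$ is \emph{area-preserving} if $|f(E)|=|E|$ for all Borel sets $E$. It is \emph{piecewise affine} if it is affine on the triangles of a locally finite triangulation. Our subject is the \emph{incompressible Ball--Evans problem}.

\begin{problem}
\emph{Let $f\in W^{1,p}(\Omega,\R^2)$ be a homeomorphism with $\det Df=1$ almost everywhere. Is $f$ a limit in $W^{1,p}$ of diffeomorphisms, or of piecewise affine homeomorphisms, whose Jacobian is also equal to one?}
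\end{problem}

The question is due to A.~Azevedo. It appears as Open problem 5 in Hencl's survey \cite{He}, where it is posed in all dimensions and noted to be open already in the plane. Our main result is the following.

\begin{theorem}\label{main}
Let $1<p<\infty$ and let $f\in W^{1,p}(\Omega,\R^2)$ be an area-preserving homeomorphism of $\Omega$ onto $\Omega'$. For every $\varepsilon>0$ and every continuous $\eta\colon\Omega\to(0,\infty)$ there is an area-preserving $C^\infty$-diffeomorphism $h$ of $\Omega$ onto $\Omega'$ such that
\[
\int_\Omega|Dh-Df|^p<\varepsilon\qquad\text{and}\qquad |h-f|<\eta\ \text{ in }\Omega .
\]
There is also an area-preserving piecewise affine homeomorphism with these properties.
\end{theorem}

Nothing is assumed about the boundaries of the domains. By the area formula, a Sobolev homeomorphism with Jacobian one is area-preserving exactly when it satisfies the Lusin condition $(N)$. This condition is automatic for $p\ge2$, see \cite[Chapter 4]{HKb}. Together with Proposition~\ref{necessary} and Example~\ref{example}, Theorem~\ref{main} therefore answers the Problem for all finite exponents.

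\begin{theorem}\label{answer}
The answer to the Problem is positive for $2\le p<\infty$ and negative for $1\le p<2$. If $1<p<2$, then $f$ can be approximated if and only if it satisfies the condition $(N)$.
\end{theorem}

We do not decide whether $(N)$ is sufficient when $p=1$, and the method is restricted to the plane.

The interest in such questions comes from Nonlinear Elasticity \cite{Ba}. One wants to know whether smooth deformations, or finite elements, reach the infimum of a stored energy over the Sobolev deformations. For incompressible materials the approximating maps must satisfy the constraint exactly. The next statement excludes such a Lavrentiev gap for homeomorphisms, for instance in the planar incompressible neo-Hookean model.

\begin{corollary}\label{cor}
For $f$ as in Theorem~\ref{main} there are area-preserving diffeomorphisms $h_k\in f+W^{1,p}_0(\Omega,\R^2)$ of $\Omega$ onto $\Omega'$ with $h_k\to f$ in $W^{1,p}(\Omega)$ and $Dh_k^{-1}\to Df^{-1}$ in $L^p(\Omega')$. Moreover, $\int_\Omega \mathbf E(Dh_k)\to\int_\Omega \mathbf E(Df)$ for every continuous function $\mathbf E$ on $\{|\det A|=1\}$ with $|\mathbf E(A)|\le C|A|^p$.
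\end{corollary}

Indeed, we may let $\eta$ tend to zero at $\partial\Omega$ and at infinity. The inverses converge locally uniformly. A $2\times2$ matrix of determinant $\pm1$ has the same Hilbert--Schmidt norm as its inverse, so the $L^p$-norms of $Dh_k^{-1}$ converge to that of $Df^{-1}$. Uniform convexity then gives strong convergence. The last claim is Vitali's theorem.

Without the constraint, the planar approximation problem was solved by Iwaniec, Kovalev and Onninen \cite{IKO} for $p>1$ and by Hencl and Pratelli \cite{HP} for $p=1$. Simultaneous approximation of the inverse was obtained by Daneri and Pratelli \cite{DP} for bi-Lipschitz maps and by Pratelli \cite{Pr} for $p=1$. A solution in dimension three appears in the recent preprints \cite{OA}. None of these results prescribes the Jacobian. In the other direction, Oh \cite{Oh} and Sikorav \cite{Si} approximate area-preserving homeomorphisms by area-preserving diffeomorphisms uniformly, with no control of derivatives. The two kinds of results cannot simply be combined by correcting the Jacobian afterwards, since even a continuous positive density need not be the Jacobian of a bi-Lipschitz map \cite{BK,Mc}.

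Our general plan of filling cells by Lipschitz maps follows the extension method of Hencl, Koski and Onninen \cite{HKO}. They retain only the images of a grid and refill each cell along a one-parameter family of curves. The topological moves are made in separate intervals of the parameter. The resulting Lipschitz constant depends on the lengths of the image curves but not on their shape. They also estimate the diameters of the image cells by monotonicity and the maximal function. We use this estimate, and our filling of a cell has some resemblance to theirs. Here the domain and the target are treated alike. We record $f$ in an abstract weighted complex $\K$ and realize $\K$ twice, by Lipschitz maps $X\colon\K\to\Omega$ and $Y\colon\K\to\Omega'$ which have the same prescribed Jacobian. Then $h=Y\circ X^{-1}$ preserves area exactly, and
\begin{equation}\label{basic}
|Dh|\circ X\le \frac{|DX|\,|DY|}{|\det DX|}.
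\end{equation}

Some other ingredients are borrowed as well. The walk between a spanning tree and its dual is classical in the enumeration of maps \cite{Mu}. The second coordinate in Section~\ref{s:cell} is that of Knothe's rearrangement \cite{Kn}. Giving each cell a width proportional to its weight is familiar from cartograms \cite{AB}. The separation into good and bad squares is that of \cite{DP,HP}.

\section{Estimates for oscillation and area}

We write $|A|$ for the operator norm. The letters $c,C$ denote positive constants that depend at most on $p$, unless another dependence is shown.

Let $f$ be as in Theorem~\ref{main}. It is differentiable almost everywhere \cite{HKb}, with $|\det Df|=1$. Hence $|Df|\ge1$ and $|\Omega|<\infty$. By \cite{HK} we have $f^{-1}\in W^{1,1}_{\rm loc}$, and $|Df^{-1}|\circ f=|Df|$ gives $Df^{-1}\in L^p(\Omega')$. Let $M$ and $M'$ be the Hardy--Littlewood maximal functions of $|Df|\chi_\Omega$ and $|Df^{-1}|\chi_{\Omega'}$. They are at least $1$ on $\Omega$ and $\Omega'$, respectively, and since $p>1$,
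\[
g:=M+M'\circ f\in L^p(\Omega).
\]
As $f$ is a homeomorphism, $\diam f(B(x,r))\le\int_{\partial B(x,s)}|Df|$ for almost every $s\in(r,2r)$. Integration in $s$ gives
\begin{equation}\label{osc}
|f(x)-f(z)|\le CM(x)|x-z|\qquad\text{if }|x-z|\le\tfrac14\dist(x,\partial\Omega).
\end{equation}
The same holds for $f^{-1}$ and $M'$.

\begin{lemma}\label{cross}
Let $B(x_0,r)\Subset\Omega$ and $B(f(x_0),r')\Subset\Omega'$. Let $U$ be the component of $B(x_0,r)\cap f^{-1}(B(f(x_0),r'))$ containing $x_0$. If $r'/r+r/r'\le Cg$ on $U$, then
\[
(rr')^p\,|U|^{1-p}\le C\int_Ug^p .
\]
\end{lemma}

\begin{proof}
For $s,s'\in(\frac12,1)$ put $B=B(x_0,sr)$ and $B'=f^{-1}(B(f(x_0),s'r'))$. The component $W$ of $B\cap B'$ containing $x_0$ is simply connected, so $\partial W$ is connected. Also $\overline W\subset U$.

\emph{Case 1. For some $s,s'$ the set $\partial W$ lies in $\partial B$ or in $\partial B'$.} Then $W=B$ or $W=B'$, so $|U|\ge\frac12\min\{r,r'\}^2$. Hence $rr'/|U|\le Cg$ on $U$, and the claim follows.

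\emph{Case 2. This never happens.} By connectedness $\partial W$ meets $\partial B\cap\partial B'$ for all $s,s'$. Thus $|f-f(x_0)|$ takes every value in $(r'/2,r')$ on $U\cap\partial B(x_0,sr)$. For almost every $s$ the integral of $|Df|$ over this set is therefore at least $r'/2$. Consequently $\int_U|Df|\ge rr'/4$, and H\"older's inequality completes the proof.
\end{proof}

We also need an elementary piecewise affine version of Moser's theorem; compare \cite{HPa}. Derivatives on an abstract triangle are computed as if it were equilateral with unit sides.

\begin{lemma}\label{mass}
Let $P$ be a surface made of at most $n$ triangles and connected through their sides. Let $a$ and $b$ be measures of equal total mass, uniform on each triangle. Assume that all the masses of triangles, for $a$ and $b$ together, are within a factor $n$ of each other. Then a piecewise affine homeomorphism $\Psi$ of $P$, fixing the boundary sides pointwise, carries $a$ to $b$ and satisfies $|D\Psi|+|D\Psi^{-1}|\le C(n)$. For fixed $P$ and $a$, it tends uniformly to the identity as $b\to a$.
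\end{lemma}

\begin{proof}
Two adjacent triangles form a rhombus. Move the midpoint of their common side along the other diagonal, and extend affinely to the four triangles around it. The Jacobian is constant on each of the two original triangles. For a suitable position of the midpoint this map $\Psi_a$ carries $a$ to a multiple of area, and we take $\Psi_b^{-1}\circ\Psi_a$.

In general $b-a$ is a sum of transfers between adjacent triangles, along a spanning tree of the dual graph. Perform these in $N(n)$ rounds, moving the fraction $1/N(n)$ of each in every round. If $N(n)$ is large, no mass falls below half of the smallest given one.
\end{proof}

\begin{lemma}\label{cutoff}
Let $P_2\subset\operatorname{int}P_1$ be concentric closed squares and let $\beta>0$. There is $\delta>0$ with the following property. For every area-preserving embedding $\varphi\colon P_1\to\R^2$ with $|\varphi-\id|<\delta$ there is an area-preserving embedding $\tilde\varphi$ with $\tilde\varphi=\varphi$ on $\partial P_1$, $\tilde\varphi=\id$ on $P_2$, and $|\tilde\varphi-\id|<\beta$.
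\end{lemma}

\begin{proof}
By \cite[Theorem 5.1]{EK}, for small $\delta$ there is a homeomorphism $H$ which equals $\varphi$ on $P_2$, is supported in a fixed compact subset of $\operatorname{int}P_1$, and tends to the identity as $\delta\to0$. Put $\varphi_1=H^{-1}\circ\varphi$. On the annulus $P=P_1\setminus\operatorname{int}P_2$ consider the measure $\nu(E)=|\varphi_1(E)|$. It has total mass $|P|$ and vanishes on $\partial P$.

Fix a triangulation of $P$ with mesh less than $\beta/4$ in which no interior edge has both ends on $\partial P$. Perturb the interior vertices so that the edges are $\nu$-null. The Oxtoby--Ulam theorem \cite{OU} says that two nonatomic measures on a closed disk, of equal mass, positive on open sets and zero on the boundary, differ by a homeomorphism fixing the boundary. So, after precomposing $\varphi_1$ with a homeomorphism that preserves each triangle $T$, we may assume that $\nu$ is uniform on each $T$. Since $\nu(T)\to|T|$ as $\delta\to0$, Lemma~\ref{mass} turns $\nu$ into area by a homeomorphism close to the identity.
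\end{proof}

\section{The condition $(N)$ and an example}

\begin{proposition}\label{necessary}
If a homeomorphism $f$ is a limit in $W^{1,1}_{\rm loc}$ of area-preserving diffeomorphisms or piecewise affine homeomorphisms $h_k$, then $f$ is area-preserving.
\end{proposition}

\begin{proof}
Along a subsequence, $h_k\to f$ in $W^{1,1}(\partial P)$ for almost every rectangle $P\Subset\Omega$ with sides parallel to the axes. Green's formula for rectifiable Jordan curves gives
\[
|f(P)|=\Big|\int_{\partial P}f^1\,df^2\Big|=\lim_k\Big|\int_{\partial P}h_k^1\,dh_k^2\Big|=|P|.
\]
These rectangles determine the measure $E\mapsto|f(E)|$.
\end{proof}

\begin{example}\label{example}
There is a homeomorphism $f$ of $[-1,1]^2$ onto $[-\sqrt2,\sqrt2]^2$ which belongs to $W^{1,p}$ for all $p<2$ and has $\det Df=1$ almost everywhere.
\end{example}

\begin{proof}
We adapt Ponomarev's construction, see \cite[Chapter 4]{HKb}. Let $a_k=4^{-k}$ and $b_k=(a_k^2+4^{-k})^{1/2}$ for $k\ge0$. A square of generation $k$ has half-side $a_k$ in the domain and $b_k$ in the target. Cut it into quarters and place a square of generation $k+1$ in the middle of each. Map the remaining frame of a quarter onto the corresponding frame by
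\[
x\mapsto\big(\|x\|_\infty^2+4^{-k-1}\big)^{1/2}\frac{x}{\|x\|_\infty},
\]
in coordinates centered at the two quarters. This map has Jacobian one, is linear on both boundary components, and has derivative at most $C2^k$.

Stopping at generation $k$ with linear maps gives homeomorphisms $f_k$ which converge uniformly to a homeomorphism $f$. The squares of generation $k$ have total area $4^{1-k}$. So the frames have full measure, and $\int|Df_k|^p\le C\sum_j2^{jp}4^{-j}<\infty$.
\end{proof}

\section{A common decomposition of the domain and the target}

\begin{definition}
A \emph{weighted graph} in $\Omega$ consists of a connected, locally finite embedded graph $G$, whose faces are open disks with compact closure in $\Omega$, and a partition of $\Omega$ into Borel sets $V_e$ of positive area, one for each edge $e$. The \emph{weight} of $e$ is $w_e=|V_e|$.
\end{definition}

Choose a point in each face and join it by disjoint arcs to all corners of that face. This cuts $\Omega$ into quadrilaterals $Q_e$. One diagonal of $Q_e$ is $e$, and the other is the dual edge $e^*$. We identify each $Q_e$ with a unit square, consistently along the sides, and call the resulting complex $\K$. As a topological space $\K$ is $\Omega$, but derivatives on $\K$ always refer to the unit squares. Let $\mu$ be the measure on $\K$ with density $w_e$ on $Q_e$.

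An area-preserving homeomorphism $F\colon\Omega\to\Omega'$ carries $G$ to a weighted graph in $\Omega'$ with the same $\K$ and $\mu$. Suppose that positive functions $\varrho$ on $\Omega$ and $\varrho'$ on $\Omega'$ are given as well. A set is \emph{$C$-small at $x$} if it lies in $B(x,C\varrho(x))$ and its image under $F$ lies in $B(F(x),C\varrho'(F(x)))$. Let $U(x)$ be the component containing $x$ of the largest set that is $1$-small at $x$.

\begin{lemma}\label{graph}
There are absolute constants $\kappa_0,C_1>0$ with the following property. Suppose that $\varrho,\varrho'$ are $\kappa_0$-Lipschitz and at most $\kappa_0$ times the distance to the boundary. Then there is a weighted graph with vertices $x_i$ such that
\begin{enumerate}
\item the sets $U_i=U(x_i)$ are pairwise disjoint;
\item each edge $e$ has a distinguished endpoint $x_{i(e)}$, its \emph{tail}, with $w_e\ge|U_{i(e)}|/5$, and each vertex is the tail of at most five edges;
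\item $Q_e\cup V_e$ is $C_1$-small at the tail of $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $\kappa_0$ so small that $\varrho$ and $\varrho'\circ F$ are nearly constant on all the $C$-small sets that occur. Choose a maximal family of points $x_i$ satisfying (1). It is locally finite, because $U(x)$ contains a disk about $x$ whose radius is locally bounded below. By maximality, every $U(x)$ meets some $U_i$.

\emph{Step 1. A forest of small trees.} Take a locally finite triangulation $\Sigma$ of $\Omega$ with all $x_i$ among its vertices and with each triangle $1$-small at each of its points. Cover $\Omega$ by disks $B_a=B(z_a,\varrho(z_a))$ which fall into $J$ classes, with $J$ absolute, so that the disks $10B_a$ in one class are disjoint. Cover $\Omega'$ by disks $B'_b$ in the same way. The pairs $(a,b)$ then fall into $J^2$ classes.

A vertex $v\in B_a\cap F^{-1}(B'_b)$ of $\Sigma$ is joined to some $x_i$ in $U(v)\cup U_i$. Hence it is joined to $x_i$ by an edge path in $10B_a\cap F^{-1}(10B_b')$. Start with the forest consisting of the points $x_i$, and treat the $J^2$ classes in turn. For each pair $(a,b)$ and each such vertex $v$ not yet in the forest, add this path up to its first point in the forest.

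In the end every vertex of $\Sigma$ belongs to a tree containing exactly one $x_i$. Its path to $x_i$ is covered by at most $J^2$ of the sets $10B_a\cap F^{-1}(10B_b')$. So the tree is $C$-small at $x_i$.

\emph{Step 2. The graph.} For each pair of distinct trees joined by edges of $\Sigma$, keep one such edge. Prolong the kept edges to the points $x_i$ by arcs that run close to the trees and meet only at these points. We obtain a connected, locally finite, simple plane graph $G$ with $C$-small edges.

Any closed curve can be pushed into the edges of $\Sigma$, and then into $G$, with displacement at most $C\varrho$ in the domain and $C\varrho'$ in the target. Apply this to the circle of radius $C'\varrho(x)$ about a point $x\notin G$, where $C'\gg C$. We obtain a closed path in $G$ that winds around $x$. Hence the face containing $x$ lies in $B(x,2C'\varrho(x))$. The same argument applies in $\Omega'$. So the faces are $C$-small, and they are disks because $G$ is connected.

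\emph{Step 3. The weights.} Partition $\Omega$ into Borel sets $V_i\supset U_i$ with $V_i$ being $C$-small at $x_i$. Every finite simple planar graph has a vertex of degree at most five. By induction and a diagonal argument, $G$ can be oriented with at most five edges leaving each vertex. Divide $V_i$ into parts of equal area and give one to each edge leaving $x_i$. If there is no such edge, give $V_i$ to any edge at $x_i$. Let $V_e$ be the union of the parts given to $e$.
\end{proof}

\section{Filling one cell}\label{s:cell}

Let $\tau$ be a finite plane tree with at least one edge. Walk once around $\tau$, so that each edge is traversed twice. For each traversal take a unit square and glue its top side to the edge. Glue consecutive squares along their vertical sides, which we call \emph{rungs}. The result is a closed disk, the \emph{ladder} over $\tau$. Its boundary consists of the bases of the squares.

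Give each square a constant density $w>0$, and let $m$ be the total mass. Select one rung, the \emph{seam}, and cut the ladder along it. Put
\[
\Delta=\{(x,y):0\le y\le2,\ 0\le x\le1-y/2\}.
\]
The point of the next lemma is that its constant depends neither on the tree nor on the densities.

\begin{lemma}\label{ladder}
There is a piecewise affine homeomorphism $\Phi$ of the cut ladder onto $\Delta$ such that $|D\Phi|\le C$ and $|\det D\Phi|=w/m$ on each square. The bases are mapped to $[0,1]\times\{0\}$ with speed $w/m$. The two copies of a point of the seam are mapped to points of equal height on the other two sides of $\Delta$.
\end{lemma}

\begin{proof}
We may assume that $m=1$. Root $\tau$ at the top of the seam.

\emph{Step 1. The height function.} If a vertex $v$ has children, let $d(v)$ be the total mass of the squares attached to the edges from $v$ to its children. List these vertices so that each comes after its descendants, and put
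\[
y(v)=1+2\sum_{u\text{ up to and including }v}d(u).
\]
At childless vertices put $y=1$. The root has height $3$, and the intervals $[y(v)-2d(v),y(v)]$ tile $[1,3]$. We reserve the interval $I_v=[y(v)-d(v),y(v)]$ for the passage of the level curves through $v$.

Consider a square $[0,1]^2$ whose top joins a child $u=(0,1)$ to its parent $v=(1,1)$. Put
\[
\sigma=\tfrac14\big(y(v)-d(v)-y(u)\big)\in(0,\tfrac12],\qquad n=(\sigma,1),\qquad q=(\tfrac12,\tfrac12).
\]
Set $y=0$ on the base, $y(n)=y(v)-d(v)$ and $y(q)=\frac12$. Extend $y$ affinely to the five triangles with apex $q$. These definitions agree on the rungs and on the tree.

The slope of $y$ on $[u,n]$ is $4$, and $c\le|\nabla y|\le C$ on all five triangles. On their sides other than the base, the slope of $y$ is at least $c$, with one exception. On $[n,v]$ it is at least $d(v)$, and there $y\in I_v$.

For $0<t<y(v)$ the set $\{y=t\}$ in this square is an arc from the right rung to the left rung or the top. For $t\ge y(v)$ it is at most a point. The set $\tau\cap\{y\ge t\}$ is connected. So for $0<t<3$ the arcs join, in the order of the walk, to a Jordan curve which meets the seam once.

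\emph{Step 2. The second coordinate.} Put the measure $w|\nabla y|^{-1}ds$ on the level curves. Let $x$ be the measure of the arc from the seam to a given point, in the direction of the walk. Let $W(t)$ be the measure of the whole curve $\{y=t\}$.

Only the bases are level sides. So the contribution of one triangle to $W$ is continuous and piecewise linear for $t>0$. If the level segment ends on sides where $y$ has slopes $s_1$ and $s_2$, the derivative of this contribution is at most $Cw(1/s_1+1/s_2)$. This is at most $Cw$, except that it may be as large as $Cw/d(v)$ when $t\in I_v$ and $v$ is the parent vertex of the square. The intervals $I_v$ are disjoint. By the definition of $d(v)$, the absolute values of all these derivatives therefore add up to at most $C$. The same bounds apply to the last, incomplete segment in the definition of $x$. Hence
\[
|\nabla x|\le C,\qquad|W'|\le C .
\]
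Thus $(x,y)$ is a piecewise affine homeomorphism of the cut ladder onto $\{0\le x\le W(y)\}$, and its Jacobian is $\pm w$. On a triangle adjacent to a base we have $|\nabla y|=1$. So $x$ has speed $w$ on the base, and $W(0)=1$.

In a square with parent vertex $v$, the level arc has length at least $\frac12$ if $t\le y(v)-d(v)$. It has length at least $c(y(v)-t)/d(v)$ if $t\in I_v$. Therefore
\[
W(t)\ge c\sum_v\min\{d(v),(y(v)-t)_+\}\ge c(3-t).
\]
As $W(3)=0$, it follows that $W(t)$ is comparable to $3-t$.

\emph{Step 3. Straightening the side.} Match the level $t$ with the level $t'$ of $\Delta$ that has the same area above it, so that $(1-t'/2)^2=\int_t^3W$. The widths at matched levels are comparable, and $c\le dt'/dt\le C$.

Above the last breakpoint of $W$ both regions are triangles of bounded shape and equal area, and we map one affinely onto the other. Cut the rest into thin horizontal trapezoids at matched levels, including all breakpoints. Cut a trapezoid of height $\delta$ into about $W/\delta$ parts by dividing both horizontal sides equally, and cut its partner in the same way. Corresponding parts have equal areas, comparable sizes and bounded shapes. By Lemma~\ref{mass} they are related by piecewise affine, area-preserving, $C$-bi-Lipschitz maps that are affine on the sides. These maps fit together. Composing them with $(x,y)$ gives $\Phi$.
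\end{proof}

\section{Realizing the weighted graph}

A \emph{realization} of a weighted graph in $\Omega$ is a piecewise affine homeomorphism $X\colon\K\to\Omega$ with $|\det DX|=w_e$ on $Q_e$. We construct one with the help of a much coarser, locally finite, rectilinear triangulation $\T$ of $\Omega$. Two triangles are \emph{one step} apart if they intersect.

The proof below supplies constants $\theta(D)>0$ and $k(D),C(D)<\infty$, monotone in $D$. We call $T\in\T$ \emph{$D$-regular} if every triangle $T'$ within $k(D)$ steps of $T$ has two properties:
\begin{itemize}
\item its angles are at least $1/D$;
\item each set $Q_e\cup V_e$ meeting $T'$ has diameter at most $\theta(D)\diam T'$.
\end{itemize}

\begin{proposition}\label{realize}
Let $D_0\le D_1$, and suppose that every triangle is $D_0$-regular or $D_1$-regular.
\begin{enumerate}[(a)]
\item There is a realization $X$ such that
\[
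|DX(u)|+|X(u)-u|\le C(D)\diam T\qquad\text{for almost every }u\in Q_e,
\]
whenever $Q_e$ meets a $D$-regular triangle $T$, $D\in\{D_0,D_1\}$.
\item Let $F\colon\Omega\to\Omega'$ be an area-preserving homeomorphism, and let $\T'$ satisfy the same hypothesis with respect to $F(G)$. Suppose that on each of some disjoint open sets $O_j$ the map $F$ is affine and carries triangles of $\T$ to triangles of $\T'$. Then the realizations $X$ of $G$ and $Y$ of $F(G)$ in \textup{(a)} can be chosen so that $Y=F\circ X$ on every $Q_e$ whose $k(D_1)$-step neighborhood lies in some $O_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof the constants depend on the local value of $D$, and $\theta$ is small in terms of $D$. Nearby triangles have comparable sizes. The faces of $G$ have diameter at most $C\theta$ times that size.

\emph{Step 1. Two families of trees.} For each vertex $z$ of $\T$, choose a vertex of $G$ on a closed face containing $z$. For each edge $zz'$ of $\T$, join the two chosen vertices by following the boundaries of the faces met by the segment, in order. Erase the loops of this walk. The result is a simple path which advances monotonically along $zz'$, up to an error $C\theta|z-z'|$. We call \emph{special} the edge at which it passes to the second half of the segment.

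Removing the special edge leaves two halves, which stay close to the two halves of $zz'$. Halves belonging to different vertices of $\T$ are disjoint. Choose a spanning tree in the union of the halves at $z$.

For $T\in\T$, three special edges and three paths in these trees form a Jordan curve $\gamma_T$. It is homotopic to $\partial T$ in a thin neighborhood of the edges of $\T$. Orient all triangles counterclockwise. The locally finite sum $\sum_T\gamma_T$ vanishes as a chain: each special edge is used once in each direction, and the paths in one tree form a closed walk. So the sum of the winding numbers is constant in $\Omega$, and at a barycenter it equals one. Hence the disks bounded by the curves $\gamma_T$ tile $\Omega$, in the same pattern as $\T$. The disk of $T$ contains all of $T$ outside the thin neighborhood.

We now enlarge the trees twice. Let $K_z$ be the set where the barycentric coordinate of $z$ is at least $2/3$. The tree at $z$ and the boundaries of the faces meeting $K_z$ form a connected graph. These graphs are disjoint for different $z$, and we extend each tree to span its graph. Next, inside each disk, attach all remaining vertices to the trees. We obtain finite trees $\tau_z$ which partition the vertices of $G$.

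In the disk of $T$, consider the dual edges $e^*$ for which $e$ is neither special nor in a tree. They form a tree $\tau_T$ through all the faces in this disk. Indeed, the trees $\tau_z$ do not disconnect the disk, and a dual cycle would separate a vertex from $\gamma_T$.

\emph{Step 2. Cutting $\K$ into ladders.} If $e$ is not special, exactly one diagonal of $Q_e$ is a tree edge. It divides $Q_e$ into two triangles. Cut each of them, along its midline parallel to this diagonal, into a trapezoid and a small triangle. If $e$ is special, cut $Q_e$ along its two midlines into four squares, and cut these into eight small triangles by the segments from the center to the corners. All these midlines will be called \emph{interfaces}.

Each small triangle has its base on an interface and its apex on a tree. Split it along the median from the apex, and add the half of the median next to the apex to the tree as a pendant edge. The two parts are now quadrilaterals, each with a base, two rungs and a tree edge. Thus $\K$ is cut along the interfaces into ladders over the enlarged trees $\tau_z$ and $\tau_T$.

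Give a trapezoid the mass $w_e/4$. Give half of a small triangle the mass $w_e/8$, or $w_e/16$ if $e$ is special. Identify each quadrilateral with a unit square by a fixed piecewise affine map, affine on the sides, and spread its mass uniformly. The total mass in $Q_e$ is $w_e$. By Lemma~\ref{mass}, a fixed homeomorphism of the square, equal to the identity on its boundary, turns this measure into $\mu$. We may therefore assume that they coincide. The two sides of an interface give it the same parametrization by mass.

By Step 1, the ladders over $\tau_z$ and $\tau_T$ share an arc $I(z,T)$ exactly when $z$ is a vertex of $T$. This arc ends at the centers of the two special squares that belong to the sides of $T$ at $z$. Let $m(z,T)$ be the mass of the quadrilaterals along one side of it. Then
\begin{equation}\label{heavy}
c|T|\le m(z,T)\le C|T|.
\end{equation}
The upper bound holds because the corresponding sets $V_e$ are disjoint and lie within boundedly many steps of $T$. For the lower bound, consider the part of $T$ where the barycentric coordinate of $z$ is at least $3/4$ and the other two are at least $1/10$. If $V_e$ meets this part, then both endpoints of $e$ lie in $\tau_z$, and $Q_e$ lies in the disk of $T$. So $Q_e$ contributes $w_e/2$ to $m(z,T)$. These sets $V_e$ cover an area of at least $|T|/400$.

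\emph{Step 3. A first map.} Join the midpoints of the sides in each triangle of $\T$. This cuts $\Omega$ into a middle triangle for each $T$ and a polygon around each vertex $z$. The pattern is the same as that of the ladders. Cone the middle triangles from their barycenters and the polygons from the points $z$. We obtain a subdivision $\T^*$ of $\T$.

In each ladder choose a seam starting at the center of a special square, and apply Lemma~\ref{ladder}. The arcs $I(z,T)$ correspond to intervals in the base of $\Delta$, of length at least $c$ by \eqref{heavy}. Map the cones over these intervals affinely onto the corresponding triangles of $\T^*$. The maps agree on the seams and on the interfaces.

They define a piecewise affine homeomorphism $X_1\colon\K\to\Omega$. Its derivative is at most $C$ times the local size of $\T$, and it moves points by at most an absolute number of steps. It carries $\mu$ to a measure that is uniform on each $S\in\T^*$. By \eqref{heavy}, the mass $m_S$ of $S$ is comparable to $|S|$.

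\emph{Step 4. Correcting the density.} For $S,S'\in\T^*$ put
\[
\gamma_{SS'}=\sum_e\frac{\mu(Q_e\cap X_1^{-1}(S))\,|V_e\cap S'|}{w_e}.
\]
Then $\sum_{S'}\gamma_{SS'}=m_S$ and $\sum_S\gamma_{SS'}=|S'|$. There is an absolute $n_0$ such that $\gamma_{SS'}=0$ unless $S'$ lies in the patch $P_S$ of triangles of $\T^*$ within $n_0$ steps of $S$. Color the patches so that patches of the same color are disjoint. A greedy choice gives each patch a color number at most $C(D)$.

Go through the colors in order. In each patch $P_S$ use Lemma~\ref{mass} to transfer the mass $\gamma_{SS'}/2$ from $S$ to every $S'$. Then repeat the whole procedure once. Each triangle $S$ has mass at least $m_S/2$ during the first round, at least $|S|/2$ during the second, and at most $m_S+|S|$ throughout. So the lemma applies with bounded constants, and the final measure is area.

A point starting near a $D$-regular triangle is moved at most $C(D)$ times, each time within one patch. We choose $k(D)$ so large that it never leaves the region where these bounds hold. Composing $X_1$ with the corrections proves (a).

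\emph{Step 5. Proof of \textup{(b)}.} Every choice above is attached to one vertex, edge, triangle or patch. It is restricted only by earlier choices within boundedly many steps. These restrictions are invariant under area-preserving affine maps, and so are the constructions in Lemmas~\ref{mass} and~\ref{ladder}. Construct $X$ first. When constructing $Y$, at each stage copy the choices that lie sufficiently deep in the sets $O_j$, and then make the remaining ones. A partial coloring can be completed greedily. Only boundedly many steps of depth are lost in total, which proves (b) if $k(D_1)$ is large.
\end{proof}

\section{The piecewise affine approximation}

We prove the last statement of Theorem~\ref{main}. We need a $1/50$-Lipschitz size function $s>0$ which is at most $1/50$ of the distance to $\partial\Omega$. Given such a function, take a maximal set of points with $|z-z'|\ge\min\{s(z),s(z')\}$. An empty disk with center $x$ has radius at most $s(x)$. So the Delaunay subdivision is determined locally and covers $\Omega$. Divide its non-triangular cells by diagonals. The triangles have sides and circumradii comparable to $s$, and hence angles at least $1/D_0$ for an absolute $D_0$.

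Fix a large absolute multiple $L$ of $C_1/\theta(D_0)$, and put $\kappa=\min\{\kappa_0,1/(100L)\}$.

\medskip
\emph{Step 1. Good squares.} By the theorems of Lusin and Egorov there is a compact set $E\subset\Omega$, with $\int_{\Omega\setminus E}g^p$ as small as we wish, on which the following hold:
\begin{itemize}
\item $|\det Df|=1$ and $|Df|\le\Lambda$ for some $\Lambda<\infty$;
\item $f$ is differentiable, uniformly at the points of $E$;
\item the points of $E$ are, uniformly, $L^p$-Lebesgue points of $Df$.
\end{itemize}
The remaining parameters are chosen in this order: large numbers $\lambda$ and $b$ depending only on $\Lambda$, then a large $N$, a small $\delta$, and a small $R$. We put $t_0=R/N$.

Call an open square $S$ of the grid $R\mathbb Z^2$ \emph{good} if it meets $E$, and let $O$ be the union of the good squares. Let $A_S$ be the affine tangent map of $f$ at a point of $S\cap E$. For small $R$,
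\begin{equation}\label{good}
|f-A_S|\le\delta R\ \text{ on }3S,\qquad\int_S|Df-DA_S|^p\le\delta|S|.
\end{equation}
Write $S(j)=\{x\in S:\dist(x,\partial S)>jbt_0\}$. Apply Lemma~\ref{cutoff}, after rescaling, to $A_S^{-1}\circ f$. If $\delta$ is small, we obtain an area-preserving homeomorphism $F\colon\Omega\to\Omega'$ with these properties:
\begin{itemize}
\item $F=f$ outside the squares $S(1)$;
\item $F=A_S$ on $S(2)$;
\item $|F-A_S|\le t_0/10$ within distance $t_0$ of $S$.
\end{itemize}
No Sobolev regularity of $F$ will be needed.

\medskip
\emph{Step 2. The scales.} Fix, independently of the other parameters, a positive continuous function
\[
t_*(z)\le\tfrac{\kappa}{10}\min\{\dist(z,\partial\Omega),\dist(f(z),\partial\Omega')\}.
\]
It will be taken small in terms of $\eta$. Let $t=\min\{t_0,t_*\}$ and
\[
\varrho(x)=\inf_{z\in\Omega}\big(t(z)+\kappa|x-z|\big),\qquad
\varrho'(y)=\inf_{z\in\Omega}\big(t(z)+\kappa|y-f(z)|\big).
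\]
These functions are positive and $\kappa$-Lipschitz, and $\varrho\le t$, $\varrho'\circ f\le t$. For small $R$ they equal $t_0$ on a neighborhood of $\overline O$ and of its image, respectively.

Given $x$, choose $z$ with $t(z)+\kappa|x-z|\le2\varrho(x)$. Then $|x-z|\le\frac14\dist(x,\partial\Omega)$, and \eqref{osc} gives
\[
\varrho'(f(x))\le t(z)+\kappa|f(x)-f(z)|\le CM(x)\varrho(x).
\]
The same argument applies to the inverse. Hence
\begin{equation}\label{ratio}
\frac{\varrho'\circ f}{\varrho}+\frac{\varrho}{\varrho'\circ f}\le Cg .
\end{equation}
Let $G$ be the weighted graph given by Lemma~\ref{graph} for $F,\varrho,\varrho'$. We write $\varrho_i=\varrho(x_i)$ and $\varrho_i'=\varrho'(F(x_i))$.

\medskip
\emph{Step 3. The triangulations.} We use the size functions
\begin{align*}
s(x)&=L\varrho(x)+\min\{\lambda t_0,\tfrac1{100}\dist(x,\R^2\setminus O)\},\\
s'(y)&=L\varrho'(y)+\min\{\lambda t_0,\tfrac1{100}\dist(y,\R^2\setminus F(O))\}.
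\end{align*}
They equal $s_0=(L+\lambda)t_0$ within distance $bt_0/(2\Lambda)$ of $S(3)$ and of $A_S(S(3))$, respectively, provided that $b$ is large.

In $S(3)$ prescribe the points of a square lattice of spacing $s_0$ whose axes are the singular directions of $DA_S$. In $A_S(S(3))$ prescribe their images. These form a rectangular lattice with spacings between $s_0/\Lambda$ and $\Lambda s_0$. Outside these regions complete both sets maximally, as above. Let $\T$ and $\T'$ be the Delaunay triangulations. Deep in the lattice regions the Delaunay cells are the lattice rectangles, and we choose corresponding diagonals. There $A_S$ carries $\T$ to $\T'$.

Triangles farther than $C\Lambda s_0$ from the lattice regions have angles at least $1/D_0$. The others have sides at least $s_0/\Lambda$ and circumradii at most $C\Lambda s_0$. Their angles are therefore at least $1/D_1$, where $D_1\ge D_0$ depends only on $\Lambda$.

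Now choose $\lambda$ large compared with $\Lambda C_1/\theta(D_1)$, and then $b$ large in terms of $\Lambda$, $\lambda$, $k(D_1)$ and $C(D_1)$. By Lemma~\ref{graph}(3) and the choice of $L$, every triangle is $D_0$-regular or $D_1$-regular. If the tail of $e$ lies outside $O$, then $Q_e$ and $F(Q_e)$ meet only $D_0$-regular triangles, of sizes comparable to $\varrho_{i(e)}$ and $\varrho'_{i(e)}$.

Let $X$ and $Y$ be given by Proposition~\ref{realize}, and put
\[
h=Y\circ X^{-1}.
\]
This is an area-preserving piecewise affine homeomorphism of $\Omega$ onto $\Omega'$. By part (b) of the proposition and the choice of $b$,
\begin{equation}\label{affine}
h=A_S\qquad\text{on }S(4).
\end{equation}

\medskip
\emph{Step 4. The estimates.} Let $x=X(u)$. If $u\notin O$, then $|x-u|+|h(x)-f(u)|\le Ct_*(u)$ with an absolute constant. If $u\in O$, this quantity is at most $C(\Lambda)R$. Hence $|h-f|<\eta$ when $t_*$ and $R$ are small enough.

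Put $Z=\bigcup_SS(4)$. The set $\Omega\setminus Z$ is covered by those $X(Q_e)$ for which the tail $x_i$ of $e$ lies outside all the squares $S(5)$. For these vertices $U_i\subset\Omega\setminus Z$. Each set $X(Q_e)$ has area $w_e$.

\emph{Case 1. The tail lies outside $O$.} By \eqref{basic} and Lemma~\ref{graph}(2),
\[
\int_{X(Q_e)}|Dh|^p\le C(\varrho_i\varrho_i')^pw_e^{1-p}\le C(\varrho_i\varrho_i')^p|U_i|^{1-p}.
\]
We have $F=f$ on $B(x_i,\varrho_i)$. By \eqref{ratio} and Lemma~\ref{cross}, the right-hand side is at most $C\int_{U_i}g^p$. The constant does not depend on $\Lambda$.

\emph{Case 2. The tail lies in $S\setminus S(5)$ for a good square $S$.} Since $|F-A_S|\le t_0/10$, the set $U_i$ contains $B(x_i,t_0/(2\Lambda))$. The same computation gives
\[
\int_{X(Q_e)}|Dh|^p\le C(\Lambda)t_0^{2p}|U_i|^{1-p}\le C(\Lambda)|U_i|.
\]
These sets $U_i$ lie within $(5b+1)t_0$ of the boundaries of the good squares. So their total area is at most $C(\Lambda)|\Omega|/N$.

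The sets $U_i$ are disjoint, and each is used at most five times. Together with \eqref{good} and \eqref{affine} this yields
\[
\int_\Omega|Dh-Df|^p\le\delta|\Omega|+C\int_{\Omega\setminus Z}g^p+\frac{C(\Lambda)|\Omega|}{N}.
\]
Finally $|E\setminus Z|\le C(\Lambda)|\Omega|/N$. Choosing first $E$, then $N$ and then $\delta$, we make the right-hand side less than $\varepsilon$. \qed

\section{Making it smooth}

It remains to approximate an area-preserving piecewise affine homeomorphism $h$ by area-preserving diffeomorphisms. For the unconstrained statement see \cite{MP}. We change $h$ near each edge and then near each vertex. Every change preserves the image and can be made as small as we like, both uniformly and in $W^{1,p}$. The triangulation is locally finite, so we can make the errors summable and keep the uniform error below any positive continuous function.

\medskip
\emph{Step 1. Edges.} Let the edge be $[0,\ell]\times\{0\}$. The two adjacent affine maps agree on it and have equal determinants. After an affine change in the target, $h(x,y)=(x+ay_+,y)$ on the two triangles, for some $a\in\R$. This is the time-one map of the Hamiltonian $H=ay_+^2/2$.

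Choose a smooth $\phi$ with $\phi(u)=u_+^2/2$ for $|u|\ge1$. Choose a smooth $\omega$ on $(0,\ell)$ with $0<\omega(x)\le\min\{x,\ell-x\}$ and with equality near the endpoints. For small $\epsilon>0$ put
\[
H_\epsilon(x,y)=a\epsilon^2\omega(x)^2\,\phi\Big(\frac{y}{\epsilon\omega(x)}\Big)\qquad\text{for }0<x<\ell,
\]
and $H_\epsilon=H$ elsewhere. Then $H_\epsilon=H$ outside the lens $\{|y|<\epsilon\omega(x)\}$. The gradient of $H_\epsilon$ is Lipschitz, uniformly in $\epsilon$. The function is smooth except on $\{y=0,\ x\notin(0,\ell)\}$, and this set consists of fixed points of its flow.

Hence the time-one map $h_\epsilon$ is area-preserving, uniformly bi-Lipschitz, and a diffeomorphism off that set. If $\epsilon|a|\le\frac12$, it agrees with $h$ outside
\[
\{|y|<2\epsilon\min\{x,\ell-x\}\}.
\]
For small $\epsilon$ these sets are disjoint for different edges. So we may replace $h$ by $h_\epsilon$ in them, and the error tends to zero with $\epsilon$. Near each endpoint $H_\epsilon$ is homogeneous of degree two, so $h_\epsilon$ is homogeneous of degree one.

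\medskip
\emph{Step 2. Vertices.} The map is now a diffeomorphism off the vertices. Translate a vertex and its image to the origin. Near the origin the map coincides with an area-preserving homeomorphism $\psi$ of $\R^2$ which is homogeneous of degree one and is a diffeomorphism of $\R^2\setminus\{0\}$.

By the smooth Schoenflies theorem and \cite{Sm}, there is a diffeomorphism of the closed unit disk onto its image under $\psi$ which agrees with $\psi$ near the circle. The two disks have equal areas. By Moser's theorem \cite{Mo} we can make this diffeomorphism area-preserving without changing it near the circle. Call the result $\psi_1$, and replace $\psi$ on $B(0,r)$ by $r\psi_1(\cdot/r)$. The Lipschitz constant does not depend on $r$, so the error tends to zero with $r$. Doing this at every vertex completes the proof of Theorem~\ref{main}. \qed

\end{document}
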